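\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Jc}{\mathcal J}
\newcommand{\nod}{\mathcal N}
\newcommand{\gfr}{\mathfrak g}
\newcommand{\sv}{\mathsf s}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Local law for the volumes of nodal domains]{Local law and Poisson statistics for the volumes of nodal domains of random band-limited functions}
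\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Beliaev and Wigman proved that the volumes of the nodal domains of a random band-limited function obey a universal law. We prove that this law holds in every interval of the bulk that is much longer than the mean spacing of the volumes, and that on the scale of the spacing the volumes form a Poisson process. This is valid for all smooth closed manifolds and all the spectral windows of their theorem. The law also holds in all short intervals simultaneously. For spherical harmonics and thin windows we find the exact threshold for this, a logarithm above the spacing.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Since the work of Berry, random sums of Laplace eigenfunctions have served as a model for highly excited states of chaotic systems. Nazarov and Sodin \cite{NS1,NS2} found the asymptotic number of their nodal domains, Sarnak and Wigman \cite{SW} sorted these domains by topology, and Beliaev and Wigman \cite{BW} sorted them by volume. The theorem of \cite{BW} counts the volumes in a fixed interval, which holds a positive proportion of all of them. Here we let the interval shrink until it holds only a few.

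Let $\M$ be a smooth closed Riemannian manifold of dimension $n\ge2$, and let $f$ be a function on $\M$ of frequency $T$. For an interval $I$, let $\nod(f;I)$ be the number of nodal domains $\omega$ of $f$ with $T^n\vol(\omega)\in I$. Let $\nod(f)$ be the number of all nodal domains.

We start with the Gaussian spherical harmonic $f_l$ of degree $T=l$ on $\mathcal S^2$. By \cite{NS1}, $\nod(f_l)$ is asymptotic in mean to $N_l=4\pi c(2,1)l^2$, where $c(2,1)>0$. By \cite[Theorem 1.1]{BW}, the ratio $\nod(f_l;(0,t))/\nod(f_l)$ tends in mean to $\Psi(t)$ at the continuity points of a distribution function $\Psi$ with support $[t_0,\infty)$, $t_0=\pi j_{0,1}^2$. We write $\Psi(I)=\int_Id\Psi$. The function $\Psi$ is smooth, and $\Psi'>0$ on $(t_0,\infty)$; see Proposition \ref{prop:density}.

\begin{theorem}\label{thm:sphere}
Let $J\subset(t_0,\infty)$ be a compact interval of positive length.
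\begin{enumerate}
\item For any intervals $I_l\subset J$ with $l^2|I_l|\to\infty$,
\[
\E\left|\frac{\nod(f_l;I_l)}{N_l\Psi(I_l)}-1\right|\to0 .
\]
\item Let $t>t_0$, and keep one nodal domain $\omega$ from each antipodal pair. The points $\frac12N_l\Psi'(t)(l^2\vol(\omega)-t)$ converge in distribution to the Poisson process of intensity one on $\R$.
\item If $l^2\delta_l/\log l\to\infty$, then
\[
\sup_{I\subset J,\ |I|\ge\delta_l}\left|\frac{\nod(f_l;I)}{\nod(f_l)\Psi(I)}-1\right|\to0\quad\text{in probability}.
\]
There is $c>0$ such that, with probability tending to one, $\nod(f_l;I)=0$ for some interval $I\subset J$ of length $c\,l^{-2}\log l$.
\end{enumerate}
\end{theorem}

Part (2) shows that the hypothesis of part (1) cannot be weakened.

\subsection{Band-limited functions}
Let $\phi_j$ be an orthonormal basis of $L^2(\M)$ with $\Delta\phi_j+t_j^2\phi_j=0$, and let $c_j$ be independent standard Gaussians. Put
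\[
f=f_{\alpha;T}=\sum_{T-\eta\le t_j\le T}c_j\phi_j .
\]
As in \cite{BW}, either $\alpha\in[0,1)$ and $\eta=(1-\alpha)T$, or $\alpha=1$ and $\eta=\eta(T)$ is any function with $\eta\to\infty$, $\eta=o(T)$. Let $N_T=c(n,\alpha)\vol(\M)T^n$, where $c(n,\alpha)>0$ is the Nazarov--Sodin constant. By \cite{NS2} and \cite[Theorem 1.5 and Proposition 5.2]{BW}, there is a distribution function $\Psi=\Psi_{n;\alpha}$, the same for all $\M$, such that
\begin{equation}\label{eq:BW}
\nod(f)/N_T\to1,\qquad \nod(f;(0,t))/N_T\to\Psi(t)
\end{equation}
in mean, whenever $\Psi$ is continuous at $t$. Put $t_0=0$ if $\alpha<1$. If $\alpha=1$, let $t_0$ be the volume of the ball whose first Dirichlet eigenvalue is $1$.

\begin{theorem}\label{thm:main}
Let $f=f_{\alpha;T}$, $0\le\alpha\le1$, and let $J\subset(t_0,\infty)$ be a compact interval of positive length.
\begin{enumerate}
\item For any intervals $I_T\subset J$ with $T^n|I_T|\to\infty$,
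\[
\E\left|\frac{\nod(f;I_T)}{N_T\Psi(I_T)}-1\right|\to0 .
\]
\item For every $t>t_0$, the points $N_T\Psi'(t)(T^n\vol(\omega)-t)$, where $\omega$ runs over the nodal domains of $f$, converge in distribution to the Poisson process of intensity one.
\item If $\delta_T=T^{-n+\epsilon}$ with $0<\epsilon<n$, then
\begin{equation}\label{eq:uniform}
\sup_{I\subset J,\ |I|\ge\delta_T}\left|\frac{\nod(f;I)}{\nod(f)\Psi(I)}-1\right|\to0\quad\text{in probability}.
\end{equation}
\item Suppose that $\eta\le T^{1-\epsilon}$ for some $\epsilon>0$. Then \eqref{eq:uniform} holds whenever $T^n\delta_T/\log T\to\infty$. There is $c>0$ such that, with probability tending to one, $\nod(f;I)=0$ for some interval $I\subset J$ of length $c\,T^{-n}\log T$.
\end{enumerate}
\end{theorem}

Thus nodal volumes obey a local law, as the eigenvalues of Wigner matrices do \cite{ESY}, and their local statistics are those of a localized random operator \cite{Mi}.

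\subsection{Some properties of the limiting distribution}
The statements above presuppose the regularity of $\Psi$ that was conjectured in \cite{BW}. We obtain it on the way, by letting $T\to\infty$ in our estimates.

\begin{proposition}\label{prop:density}
The function $\Psi_{n;\alpha}$ is smooth on $(0,\infty)$, and $\Psi_{n;\alpha}'>0$ on $(t_0,\infty)$.
\end{proposition}

Related work has treated the mean of $\Psi$ \cite{BMW}, the concentration of nodal counts \cite{NS1,Pr}, and the differentiability of component counts in the level \cite{BMM}. The closest in method are \cite{AP,PS}, which use Gaussian integration by parts to study the law of the $(n-1)$-volume of a nodal set. We know of no earlier result on the bulk distribution of domain volumes at the scale of their spacing.

\subsection{Main ideas and the plan of the paper}
The proof in \cite{BW} couples $f$ with its scaling limit. The error of that coupling is far larger than the spacing $T^{-n}$, so we work with $f$ itself. Our main estimate, Theorem \ref{thm:local}, says that the characteristic function of the volume of the domain through a given point decays faster than any power, up to frequencies $T^B$ with $B$ arbitrary.

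There are two obstacles. First, the volume jumps when a saddle crosses the level zero. We deal with this by conditioning on high order jets of $f$ at the few places where this may happen. Second, when $\alpha=1$ no solution of the Helmholtz equation is positive on the whole boundary of a domain, and the volume has critical points, for instance at the annuli of $J_0(|x|)$. We show that its second or third differential nevertheless has arbitrarily large rank. Large rank gives decay by differencing, as in Davenport's work on cubic forms \cite{Da}; the probabilistic form of differencing is the decoupling inequality used in \cite{CTV}. The rank estimates are in the spirit of Kronecker's theorem on Hankel forms and of \cite{Lu}.

Section \ref{sec:back} collects estimates on $f$. Section \ref{sec:local} proves Theorem \ref{thm:local}, and Section \ref{sec:global} deduces the results above from it.

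\section{Necessary background}\label{sec:back}

\subsection{Semiclassical estimates}
From now on the metric is multiplied by $T^2$. Distances, derivatives and volumes refer to the new metric. We write $|\omega|$ for volume, $V=|\M|$ and $L=T/\eta$. The nodal domain containing $x$ is $\omega_x$, and $v_x=|\omega_x|$. We fix $0<a<b$ with $J\subset(a,b)$.

Spherical harmonics are included by putting $T=l$, $\eta=1$, and identifying antipodal points. Then $f$ is defined up to sign. Whenever we consider finitely many small balls, we lift them to the sphere within distance $2T$ of the first.

We normalize $f$ to have average variance $1$, and let $K$ be its covariance. Let $\Hc$ be the span of the eigenfunctions in the window, with the norm $\|\cdot\|$ for which $f$ is a standard Gaussian vector. We have $\dim\Hc\asymp T^{n-1}\eta$. Let $\Jc_T$ and $\Jc$ be the Fourier transforms of the uniform probability measures on the shell $\{1-1/L\le|\xi|\le1\}$ and on the unit sphere. They are radial, and together with their derivatives they are $O((1+d)^{-1/2})$ at distance $d$. The local Weyl law \cite{Ho,CH} states that, uniformly in $x,y$,
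\begin{equation}\label{eq:weyl}
K(x,y)=\Jc_T(d(x,y))+O(1/\eta).
\end{equation}
For spherical harmonics, Hilb's formula \cite[Theorem 8.21.6]{Sz} gives \eqref{eq:weyl} with error $O(T^{-1/2})$ when $d(x,y)\le2T$. We also use the following consequence of the Hadamard parametrix \cite{So,CH}. If $\chi$ is an even Schwartz function whose Fourier transform is supported close enough to $0$, then for $T/2\le T'\le T$
\begin{equation}\label{eq:smoothed}
\sum_j\chi(t_j-T')\phi_j(x)\phi_j(y)=c_nT'^{\,n-1}\Big(\Jc\big(\tfrac{T'}Td(x,y)\big)\int\chi+O(T^{-1/2})\Big).
\end{equation}

Since $K$ is bounded and $\Delta$ is bounded on $\Hc$, elliptic regularity gives $\|h\|_{C^j}\le C_j\|h\|$ for $h\in\Hc$. By the Sobolev and Borell inequalities,
\begin{equation}\label{eq:tail}
\Pb\big(\|f\|_{C^j(B(x,R))}>M\big)\le C_jR^ne^{-c_jM^2},\qquad R\ge1 .
\end{equation}
The same holds for the image of $f$ under an operator of bounded norm on $\Hc$, such as an orthogonal projection or $L(\Delta+1)$.

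\subsection{Plane waves}\label{sec:regime}
Until the end of Section \ref{sec:local} we work along a sequence of parameters $T,\lambda$ and points $x_1,\dots,x_k$, where $k$ is fixed, $\lambda\to\infty$ and $\lambda\le T^B$. We write $X\lesssim Y$ for $X\le\lambda^{o(1)}Y$. We fix an arbitrary $A$, and call an event \emph{negligible} if it has probability $O(\lambda^{-A})$. After passing to a subsequence, there is $c_0>0$ such that:
\begin{itemize}
\item the window is either \emph{wide}, $L\lesssim1$, or \emph{narrow}, $L\ge\lambda^{c_0}$;
\item each $x_i$ is either \emph{near}, $d(x_1,x_i)\lesssim1$, or \emph{far}, $d(x_1,x_i)\ge\lambda^{c_0}$;
\item each near $x_i$ is either \emph{inner}, $d(x_1,x_i)=o(\log\lambda)$, or \emph{outer}, $d(x_1,x_i)\ge c_0\log\lambda$.
\end{itemize}
In bounds of the form $\lambda^{-c}$, the exponent $c>0$ depends only on $c_0,B,k,n$.

Given $1\le R\lesssim1$, let $\Bc$ be the union of the closed balls $B(x_i,2R)$. Let $\Bc'$ and $\Bc''$ be the unions of the near and of the far ones. On $\Bc'$ we use normal coordinates $u$ at $x_1$, in which the metric is Euclidean up to $O(1/T)$. For a narrow window, \eqref{eq:tail} shows that outside a negligible event
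\begin{equation}\label{eq:helm}
|(\Delta+1)f|\le\lambda^{-c}\quad\text{on }\Bc .
\end{equation}
For a narrow window let $\rho=1$, and let $\Sigma$ be the unit sphere. For a wide one let $\rho=1-1/(8L)$ and $\Sigma=\{\xi:||\xi|-\rho|\le1/(16L)\}$. Write $e_\xi(u)=e^{i\xi\cdot u}$.

\begin{lemma}\label{lem:waves}
\begin{enumerate}
\item For each $\xi\in\Sigma$ there is $h_\xi\in\Hc\otimes\mathbb C$ such that, uniformly in $\xi$,
\[
\|h_\xi\|\lesssim1,\qquad\|h_\xi-e_\xi\|_{C^2(\Bc')}+\|h_\xi\|_{C^2(\Bc'')}\le\lambda^{-c}.
\]
\item Outside a negligible event there is a function $F$ on $\R^n$ such that $\|f-F\|_{C^3(\Bc')}\le\lambda^{-c}$, $\widehat F$ is supported in $\{|\xi|\le5/4\}$, and $\|\widehat F\|_{C^j}\lesssim1$ for each $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\mathsf m$ be the uniform probability measure on the shell for a wide window, and on the sphere for a narrow one. Let $\mu$ be a complex measure on $\Bc$ of total variation $1$, and let $\mu'$ be its restriction to $\Bc'$. We claim that
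\begin{equation}\label{eq:lower}
\E|\mu(f)|^2\ge c\int|\mu'(e_\xi)|^2\,d\mathsf m(\xi)-\lambda^{-c}.
\end{equation}
For a wide window, and for spherical harmonics, expand the square. The part with both points in $\Bc''$ is nonnegative, and \eqref{eq:weyl} evaluates the other parts.

In the remaining cases we use a minorant, in the manner of Beurling and Selberg. Take $\chi_0\not\equiv0$ as in \eqref{eq:smoothed}, with $0\le\chi_0\le1$. For a large constant $\eta_0$, the function $\chi(t)=(1-t^2/\eta_0^2)\chi_0(t)$ has positive integral and lies below $\one_{(-\eta_0,\eta_0)}$. Sum \eqref{eq:smoothed} over $\lfloor\eta/2\eta_0\rfloor$ disjoint subwindows. We find that $K$ dominates, as a quadratic form, a kernel $c_T\Jc(d(x,y))+O(L^{-1/2})$ with $c_T\asymp1$. By \eqref{eq:smoothed} for $\chi_0$, the kernel $\Jc(d(x,y))$ is positive semidefinite up to an error $O(T^{-1/2})$. Expanding the square again gives \eqref{eq:lower}.

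By Taylor's formula, $\xi\mapsto\mu'(e_\xi)$ is within $1/\lambda$ of a polynomial of degree $\lesssim1$ on the unit ball. By Markov's inequality (Bernstein's, on the sphere), the maximum of such a polynomial on $\Sigma$ is $\lesssim$ its norm in $L^2(\mathsf m)$. Hence
\[
|\mu'(e_\xi)|\lesssim\sup_{\|h\|\le1}|\mu(h)|+\lambda^{-c},\qquad\xi\in\Sigma .
\]
The Hahn--Banach theorem now gives $h_\xi$, with $C^0$ in place of $C^2$. Interpolation with the bound $\|h_\xi\|_{C^3}\lesssim1$ completes the proof.

(2) Let $\vartheta$ be a Schwartz function such that $\widehat\vartheta=1$ for $|\xi|\le9/8$ and $\widehat\vartheta=0$ for $|\xi|\ge5/4$. Define $\vartheta_1$ by $\widehat\vartheta_1=(1-\widehat\vartheta)/(1-|\xi|^2)$. It is integrable and decays rapidly. Choose $\ell\lesssim1$ so large that $\Bc'\subset B(0,\ell/2)$ and both kernels have mass at most $1/\lambda$ outside $B(0,\ell/4)$. Let $\tilde f$ be $f$, cut off smoothly between the radii $\ell$ and $2\ell$, and put $F=\vartheta*\tilde f$. The bounds on $\widehat F$ follow from \eqref{eq:tail}.

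On $\Bc'$ the variance of $f-F$ is at most $\lambda^{-c}$. For a wide window this follows from \eqref{eq:weyl}. For a narrow one it follows from $\tilde f-F=\vartheta_1*(\Delta_{\R^n}+1)\tilde f$. Now use the Gaussian tail bound on a fine net, \eqref{eq:tail}, and interpolation.
\end{proof}

\subsection{Almost singular points and long domains}

\begin{lemma}\label{lem:cover}
Let $\tau$ be a fixed negative power of $\lambda$, and let $S=\{y\in\Bc:|f(y)|+|\nabla f(y)|\le\tau\}$. Then $\Pb(S\ne\emptyset)\lesssim\tau$. Moreover, there are a constant $q$ and a fixed negative power $\varrho$ of $\lambda$ such that, outside a negligible event, $S$ is covered by $q$ balls of radius $\varrho$.
\end{lemma}

\begin{proof}
We may take $k=1$. Let $y_1,\dots,y_q\in\Bc$ be $\varrho/2$-separated, and let $p_j$ be affine functions whose largest coefficient has modulus $1$. We first show that
\begin{equation}\label{eq:indep}
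\max_{|\xi|=\rho}\Big|\sum_jp_j(\xi)e^{i\xi\cdot y_j}\Big|\gtrsim\varrho^{C(q)} .
\end{equation}
Say that $p_1$ has the largest coefficient. Choose a great circle $\xi(\theta)$ on which $\max|p_1|\ge c$, and in whose plane every $y_1-y_j$, $j\ge2$, has a projection of length at least $c\varrho$. Each term of the sum becomes a trigonometric polynomial times $e^{i\xi(\theta)\cdot y_j}$. The operators $\partial_\theta-i\xi'(\theta)\cdot y_j-im$, $m\in\mathbb Z$, preserve this form, and a product of boundedly many of them annihilates the $j$th term. For $j\ge2$ each acts on the polynomial of the first term by a triangular matrix, with entries $\lesssim1$ and pivots of modulus at least $c\varrho$. Annihilating the terms $j=2,\dots,q$ in turn, we find that a derivative of the sum, of bounded order, has maximum $\gtrsim\varrho^C$. Every derivative is $\lesssim1$, so the Landau--Kolmogorov inequality gives \eqref{eq:indep}.

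By Lemma \ref{lem:waves}(1), the covariance matrix of $(f(y_j),\nabla f(y_j))_j$ therefore has least eigenvalue $\gtrsim\varrho^{2C(q)}$, provided that the exponent of $\varrho$ is small enough. Take a $\tau$-net of $\Bc$ with $\lesssim\tau^{-n}$ points. Suppose that $\|f\|_{C^2(\Bc)}\le\log\lambda$ and that $S$ contains $q$ points which are $\varrho$-separated. Then $|f|+|\nabla f|\lesssim\tau$ at $q$ points of the net which are $\varrho/2$-separated. This has probability $\lesssim\tau^{-nq}\tau^{(n+1)q}\varrho^{-C'(q)}$. Choose $q$ large, and then the exponent of $\varrho$ small. For $q=1$ the last factor is absent, which gives the first assertion.
\end{proof}

We shall use the following fact, obtained by moving in the direction of the gradient.
\begin{itemize}
\item[$(*)$] Let $y$ lie in a nodal domain $\omega$ of $\phi$. Suppose that $|\phi(y)|+|\nabla\phi(y)|\ge\tau$ and $\|\phi\|_{C^2(B(y,1))}\le M$, where $\tau\le1\le M$. Then $\omega\cap B(y,1)$ contains a ball of radius $c\tau/M$ on which $|\phi|\ge c\tau^2/M$.
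\end{itemize}

Call $\omega_x$ \emph{$R$-round} if it lies in $B(x,R)$ and contains a ball of radius $1/R$. Fix $a'\in(0,1)$ such that sets of volume at least $a/2$ have diameter greater than $2a'$. Put $\tau_R=R^{-1/4n}$. Call $\phi$ \emph{$R$-regular at $x$} if, within $B(x,R)$, we have $\|\phi\|_{C^2}\le1/\tau_R$ and the set $\{|\phi|+|\nabla\phi|\le\tau_R\}$ contains no path of diameter $a'$.

\begin{lemma}\label{lem:round}
Let $R\le T$ be large. For every $A'$, the probability that $f$ is not $R$-regular at $x$ is $O(R^{-A'})$. If a function is within $\tau_R/4$ in $C^2(B(x,R))$ of an $R$-regular one, and its nodal domain at $x$ has volume in $[a,b]$, then this domain is $R$-round.
\end{lemma}

\begin{proof}
For the first claim, apply \eqref{eq:tail} and Lemma \ref{lem:cover}, with $\lambda=R$, to $O(R^n)$ balls of radius $2$. For the second, $(*)$ shows that within distance $1$ of each path of diameter $a'$ in the domain, the domain contains a ball of radius $c\tau_R^2\ge1/R$. If it reached distance $R-1$ from $x$, it would contain $cR$ disjoint such balls. Their total volume $cR^{1/2}$ exceeds $b$.
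\end{proof}

In particular, for some $R\lesssim1$ the event
\begin{equation}\label{eq:long}
v_x\in[a,b],\qquad\omega_x\not\subset B(x,R)
\end{equation}
is negligible. For narrow windows we need more, and we use the idea of Landis's growth lemma.

\begin{lemma}\label{lem:landis}
For a narrow window, \eqref{eq:long} is negligible with $R=\log\lambda/\sqrt{\log\log\lambda}$.
\end{lemma}

\begin{proof}
Assume \eqref{eq:helm}, \eqref{eq:long} and $\|f\|_{C^2(B(x,2R))}\le\log\lambda$. The function $w=|f|\one_{\omega_x}$ satisfies $\Delta w+w\ge-\lambda^{-c}$ weakly. Let $m_j$ be its supremum on the shell $\{j\le d(x,\cdot)<j+1\}$. The local maximum principle \cite[Theorem 8.17]{GT} shows that either $m_j\le C\lambda^{-c}$, or
\[
m_j\le\epsilon_j\max(m_{j-1},m_j,m_{j+1}),
\]
where $\epsilon_j^2$ is a constant times the volume of $\omega_x$ in these three shells. Since $\sum\epsilon_j^2\le C$, there are $3N\ge cR$ consecutive indices $j<R$ with $\epsilon_j\le1/2$.

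Suppose that $m_j>C\lambda^{-c}$ for an index in the middle third. Move $N$ times to the larger neighbour. The values increase, so no index is repeated. The final value is at least $m_j/\prod\epsilon_i\ge m_j(N/C)^{N/2}$, which exceeds $\log\lambda$. This is impossible, so $w\le C\lambda^{-c}$ in the middle third. By $(*)$, the set $\{|f|+|\nabla f|\le\lambda^{-c/3}\}$ then contains a path of diameter $1$. By Lemma \ref{lem:cover} this is negligible.
\end{proof}

\section{Local results}\label{sec:local}

\subsection{Statement of the local result}
Let $f^s$, $0\le s\le1$, be the position at time $1-s^2$ of a Brownian motion in $\Hc$, so that $f^0=f$. Let $\Fc_s$ be generated by the $f^{s'}$ with $s'\ge s$. Given $x_1,\dots,x_k$, put $\mathbf v=(v_{x_1},\dots,v_{x_k})$, and let $\Dc$ be the event that the domains $\omega_{x_i}$ are distinct.

\begin{theorem}\label{thm:local}
Fix $k,A,B,\kappa>0$, $R_0\ge4$ and $\psi\in C_c^\infty((a,b)^k)$. There is $C$ with the following property. Let $\boldsymbol\lambda\in\R^k$, $\lambda=\max|\lambda_i|$, $0<s\le1$ and $E\in\Fc_s$. Suppose that $|\lambda_1|\ge\lambda/4$ and $(2/s)^C\le\lambda\le T^B$. Then
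\[
\big|\E\big[\one_E\one_{\Dc}\,\psi(\mathbf v)e^{i\boldsymbol\lambda\cdot\mathbf v}\big]\big|\le\lambda^{-A}
\]
in each of the following cases.
\begin{enumerate}[(a)]
\item $d(x_1,x_i)\ge T^\kappa$ for all $i\ge2$. In this case the factor $\one_\Dc$ is omitted.
\item On $E$, apart from probability $T^{-\log T}$, every $\omega_{x_i}$ with volume in $[a,b]$ is $R_0$-round.
\item $\eta\le T^{1-\kappa}$.
\end{enumerate}
\end{theorem}

If the theorem failed, it would fail along a sequence as in Section \ref{sec:regime} with $s\gtrsim1$. As $A$ is arbitrary, it is enough to prove the bound $O(\lambda^{-A})$ along a subsequence. We pass to subsequences freely.

In case (b) let $R=R_0$. Otherwise choose $R\lesssim1$ so that \eqref{eq:long} is negligible, using Lemma \ref{lem:landis} if the window is narrow. In case (c) the window is narrow. Thus $R=o(\log\lambda)$, unless we are in case (a) with a wide window.

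\subsection{Freezing the singular points}
Put $\sigma=\lambda^{-\epsilon}$ and $\tau=\sigma^{1/100n}$. Here $\epsilon\le1/32$ is so small that $1/T$, and all the errors $\lambda^{-c}$ in Lemma \ref{lem:waves}, \eqref{eq:helm} and \eqref{eq:beam} below, are at most $\sigma$. Write $f=f_0+\sigma Y$, where $f_0=f^\sigma$. Then $Y$ is a standard Gaussian vector in $\Hc$, independent of $\Fc_\sigma$, and $E\in\Fc_\sigma$.

Outside a negligible event, the set $S=\{y\in\Bc:|f_0|+|\nabla f_0|\le\tau\}$ is covered by $q$ balls of radius $\varrho$, whose centres depend only on $f_0$. Put $\beta=\lambda^{-A-1}$. Fix integers $j_0\ge4$ and $j_1>j_0+3$ such that
\[
\sigma^{j_0/2}\le\beta,\qquad\varrho^{\,j_1-j_0-1}\le\beta^{10}.
\]
Let $\|\cdot\|_*$ be the $C^{j_1}$ norm on the unit neighbourhood of $\Bc$. Let $W\subset\Hc$ consist of the functions that vanish at all the $x_i$, and vanish to order $j_1$ at the $q$ centres. It has bounded codimension. If $h\in W$, its derivatives of order at most $j_0+1$ are $O(\beta^{10}\|h\|_*)$ on $S$.

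Let $Z$ be the projection of $Y$ onto $W$, and put $f_1=f-\sigma Z$. Given $\Fc_\sigma$ and $f_1$, the vector $Z$ is standard Gaussian in $W$. Let $\Gc$ be the following event, which depends only on $f_0$ and $f_1$.
\begin{itemize}
\item $S$ is covered as above, and $\|f_0\|_*,\|Y-Z\|_*\le\log\lambda$.
\item $f_0$ satisfies Lemma \ref{lem:waves}(2), and also \eqref{eq:helm} if the window is narrow.
\item $|f_1|+|\nabla f_1|\ge\beta/2$ on $\Bc$.
\item The nodal domain $\omega_i$ of $f_1$ at $x_i$ lies in $B(x_i,R+1)$ and has volume in $[a/2,2b]$. In cases (b) and (c), the $\omega_i$ are distinct.
\end{itemize}
Assume the first three conditions, and let $h\in W$, $\|h\|_*\le\sigma\log\lambda$. On the zero set of $f_1+h$ in $\Bc$, the gradient has length at least $\tau/2$ outside $S$, and at least $\beta/4$ in $S$. So along the segment from $f_1$ to $f_1+h$ the zero set moves by an isotopy, of speed $\lesssim\sigma/\tau$, which does not cross the $x_i$. By Lemma \ref{lem:cover}, $|f|+|\nabla f|\ge\beta$ on $\Bc$ outside a negligible event. It follows that $\one_\Dc$ may be replaced by $\one_\Gc$ in our expectation, with an error $O(\lambda^{-A})$.

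Next expand $\psi$ in a Fourier integral, and discard the frequencies above $\lambda/8$. It remains to prove that, for any sequence of realizations $(f_0,f_1)\in\Gc$ and of numbers $|\gamma_i|\le2$ with $|\gamma_1|\ge1/8$,
\begin{equation}\label{eq:goal}
\E_Z\big[e^{i\lambda\Phi(\sigma Z)};\ \|Z\|_*\le\log\lambda\big]=O(\lambda^{-A}),\qquad\Phi(h)=\sum_i\gamma_iv_{x_i}(f_1+h).
\end{equation}

Let $\omega$ be a nodal domain of $\phi$ with regular boundary. Differentiating the Heaviside function of $\phi$ and integrating by parts, we find that the $j$th differential of $|\omega|$ with respect to $\phi$ is
\begin{equation}\label{eq:variation}
(h_1,\dots,h_j)\mapsto\pm\int_{\partial\omega}\mathcal A^{j-1}(h_1\cdots h_j)\frac{dS}{|\nabla\phi|},\qquad\mathcal Ag=-\operatorname{div}\frac{g\nabla\phi}{|\nabla\phi|^2}.
\end{equation}
The sign is that of $\phi$ on $\omega$. On the zero set of $\phi$,
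\begin{equation}\label{eq:euler}
\mathcal A(\phi g)=-g,\qquad\mathcal A^2(\phi^2g)=2g .
\end{equation}
For $\phi=f_1+h$ the zero set has area $\lesssim1/\tau$ outside $S$, and $\lesssim1/\beta$ in $S$. Hence, for $j\le j_0+1$ and $h_i\in W$,
\begin{equation}\label{eq:derivatives}
|D^j\Phi(h)(h_1,\dots,h_j)|\lesssim\tau^{-2j}\prod\|h_i\|_* ,
\end{equation}
and $S$ contributes at most $\beta\prod\|h_i\|_*$.

Let $\Phi_j=D^j\Phi(0)$, a multilinear form on $W$. We denote by $\sv_r$ the $r$th largest singular value.

\begin{proposition}\label{prop:rank}
For every $r$, one of the following holds along a subsequence.
\begin{enumerate}[(i)]
\item $\sv_r(\Phi_2)\ge\sigma^{1/8}$.
\item There is a subspace $W_0\subset W$ of dimension $r$ such that $\sv_{2r}(\Phi_3(w,\cdot,\cdot))\ge\sigma^{1/8}\|w\|$ for all $w\in W_0$.
\end{enumerate}
\end{proposition}

It is essential that the exponent $1/8$ does not depend on $r$.

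\begin{proof}[Proof of Theorem \ref{thm:local} assuming Proposition \ref{prop:rank}]
Let $P(z)=\sum_{j=1}^{j_0}\sigma^j\Phi_j(z,\dots,z)/j!$. By \eqref{eq:derivatives}, $\E P(Z)^2\le C$, and \eqref{eq:goal} is equivalent to $\E e^{i\lambda P(Z)}=O(\lambda^{-A})$. We first show that
\begin{equation}\label{eq:smallball}
p:=\Pb\big(\|\nabla P(Z)\|\le2\sigma^4\big)=O(\lambda^{-A}).
\end{equation}

Assume (ii). Write $Z=(Z_1+Z_2)/\sqrt2$ with $Z_1,Z_2$ independent standard Gaussian vectors, and let $Z_1',Z_2'$ be further copies. Apply the Cauchy--Schwarz inequality twice. With probability at least $p^4$, the event in \eqref{eq:smallball} occurs for all four pairs in $\{Z_1,Z_1'\}\times\{Z_2,Z_2'\}$. The second difference of $\nabla P$ over these pairs is $\sigma^3\Phi_3(X_1,X_2,\cdot)$, where $X_i=(Z_i-Z_i')/\sqrt2$, up to an error $\lesssim\sigma^4\tau^{-8}$ if the four vectors have norm $\|\cdot\|_*$ at most $\log\lambda$. Thus
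\[
p^4\le\Pb\big(\|\Phi_3(X_1,X_2,\cdot)\|\le\sigma^{1/2}\big)+O(\lambda^{-4A}).
\]
By (ii), the set of $z$ with $\sv_r(\Phi_3(z,\cdot,\cdot))\le\sigma^{1/4}$ meets each coset of $W_0$ in a set of diameter at most $2\sigma^{1/8}$. So $X_1$ lies in it with probability $O(\sigma^{r/8})$. For any other value of $X_1$, the conditional probability is $O(\sigma^{r/4})$. A large $r$ gives \eqref{eq:smallball}.

Under (i) a single difference suffices. It gives $p^2\le\Pb(\|\Phi_2(X_1,\cdot)\|\le\sigma^{1/2})+O(\lambda^{-2A})$, and this probability is $O(\sigma^{3r/8})$.

Now let $\Gamma=\|\nabla P\|^2$ and $g_0=\theta(\Gamma/\sigma^8)$, where $\theta$ is smooth, vanishes on $[0,1]$ and equals $1$ on $[4,\infty)$. Let $\mathcal L$ be the Ornstein--Uhlenbeck operator on $W$. Gaussian integration by parts gives
\[
\E[e^{i\lambda P}g_m]=\frac1{i\lambda}\E[e^{i\lambda P}g_{m+1}],\qquad g_{m+1}=-\frac{g_m}\Gamma\mathcal LP-\Big\langle\nabla\frac{g_m}\Gamma,\nabla P\Big\rangle .
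\]
By induction, $g_m$ is a finite sum of terms $\tilde\theta(\Gamma)Q$ with $|\tilde\theta|\le C_m\sigma^{-16m}$. Here $Q$ is a polynomial built from $P$ by products, $\mathcal L$, and the operation
\[
2\langle\nabla Q_1,\nabla Q_2\rangle=\mathcal L(Q_1Q_2)-Q_1\mathcal LQ_2-Q_2\mathcal LQ_1 .
\]
On polynomials of bounded degree, $\mathcal L$ is bounded in $L^2$ and all moments are comparable, uniformly in the dimension. So $\E|g_m|\le C_m\lambda^{m/2}$. Taking $m\ge2A$ and using \eqref{eq:smallball} proves \eqref{eq:goal}.
\end{proof}

\begin{remark}\label{rem:extra}
The proof gives two more facts, used only in Section \ref{sec:log}. Fix $\epsilon_0,\kappa_0>0$.

(1) Except with probability $O(T^{-A})$, if $v_x\in[a,b]$ then the gradient of $v_x$ in $\Hc$ has norm at least $T^{-\epsilon_0}$. Indeed, take $k=1$, $\lambda=T$ and $\epsilon<\epsilon_0/4$. The gradient of $z\mapsto\Phi(\sigma z)$ at $Z$ differs from $\nabla P(Z)$ by $O(\beta)$, so \eqref{eq:smallball} applies.

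(2) For $\lambda\ge T^{\epsilon_0}$, case (c) remains true with the extra factor $\prod_i\theta(T^{\kappa_0}\min_{\partial\omega_{x_i}}|\nabla f|)$, where $\theta$ is Lipschitz with compact support. Indeed, for small $\epsilon$ we have $\tau\ge T^{-\kappa_0/2}$, so this factor depends only on the zero set inside $S$. There the zero set and the gradient move by $\lesssim\beta^9$ as $f_1$ is deformed to $f$. For large $A$ we may therefore evaluate the factor at $f_1$.
\end{remark}

\subsection{Proof of Proposition \ref{prop:rank} for a wide window in case (a)}
For $\phi=f_1$ in \eqref{eq:variation}, define the distributions
\[
\Ec_j(g)=\sum_i\pm\gamma_i\int_{\partial\omega_i\setminus S}\mathcal A^{j-1}g\,\frac{dS}{|\nabla f_1|}.
\]
Then $|\Ec_j(g)|\lesssim\tau^{-2j}\|g\|_{C^{j-1}}$. On $W$, the form $\Phi_j$ is within $O(\beta)$ of $\Ec_j(h_1\cdots h_j)$. Let $F$ be given by Lemma \ref{lem:waves}(2) for $f_0$, so that $\|f_1-F\|_{C^3(\Bc')}\lesssim\sigma$.

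In the present case $x_1$ is the only near point. Let $\Ec$ be the term $i=1$ of $\Ec_2$, and put $\ell=L\log^2\lambda+10R$. On the space $\mathcal K=L^2(\R^n,e^{\ell||\xi|-\rho|}d\xi)$ consider the bilinear form
\[
\mathsf B(g,g')=\iint\Ec(e_{\xi+\xi'})g(\xi)g'(\xi')\,d\xi\,d\xi' .
\]
The frequencies outside $\Sigma$ contribute $O(1/\lambda)$ to its norm. The map $g\mapsto\int_\Sigma g(\xi)h_\xi\,d\xi$ has norm $\lesssim1$ from $\mathcal K$ to $\Hc\otimes\mathbb C$. With $m=r+\operatorname{codim}W$, Lemma \ref{lem:waves}(1) therefore gives
\begin{equation}\label{eq:transfer}
\delta:=\sv_{m+1}(\mathsf B)\lesssim\sv_r(\Phi_2)+\sigma^{1/2}.
\end{equation}

Rotate the coordinates so that $\omega_1$ projects onto an interval of length at least $a'$ on the $u_1$ axis. Let $\mathsf X$ be translation by $(1/\ell,0,\dots,0)$ in $\mathcal K$. Then $\|\mathsf X\|\le2$ and $\mathsf B(\mathsf Xg,g')=\mathsf B(g,\mathsf Xg')$. Let $\Pi$ be an orthogonal projection of rank $m$ with $\|\mathsf B((1-\Pi)\cdot,\cdot)\|\le\delta$, and put $\mathsf X_0=\Pi\mathsf X\Pi$. Up to errors $O(\delta\|g\|\|g'\|)$,
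\[
\mathsf B(\mathsf Xg,g')=\mathsf B(g,\mathsf Xg')\approx\mathsf B(\Pi g,\mathsf Xg')=\mathsf B(\mathsf X\Pi g,g')\approx\mathsf B(\mathsf X_0g,g').
\]
By induction, $\mathsf B(\mathsf X^jg,g')\approx\mathsf B(\mathsf X_0^j\Pi g,g')$. Let $p$ be the characteristic polynomial of $\mathsf X_0$ on the range of $\Pi$. It is monic, with bounded coefficients, and the Cayley--Hamilton theorem gives $\|\mathsf B(p(\mathsf X)\cdot,\cdot)\|=O(\delta)$. This form has kernel $\Ec(Qe_{\xi+\xi'})$, where $Q(u)=p(e^{iu_1/\ell})$.

Write $\overline QF=\int e_\zeta\,\varphi(\zeta)\,d\zeta$, where $\varphi$ is supported in $\{|\zeta|\le3/2\}$. Let $\chi\ge0$ be a smooth radial bump of height $1$ on the shell $||\xi|-\rho|\le1/\ell$. Since $\rho\ge7/8$, we have $\chi*\chi\gtrsim1$ on that ball. Thus
\[
\overline QF=\iint e_{\xi+\xi'}\,\frac{\varphi}{\chi*\chi}(\xi+\xi')\,\chi(\xi)\chi(\xi')\,d\xi\,d\xi' .
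\]
Every derivative of the kernel here is $\lesssim1$, and hence so is its trace norm. It follows that $|\Ec(|Q|^2F)|\lesssim\delta$. Replacing $F$ by $f_1$ and using \eqref{eq:euler}, we get
\[
\int_{\partial\omega_1\setminus S}|Q|^2\frac{dS}{|\nabla f_1|}\lesssim\delta+\sigma^{1/2}.
\]
Now $p$ has $m$ roots, and $S$ is covered by $q$ small balls. So there is a point of $\partial\omega_1$ with a neighbourhood of fixed size that misses $S$, and on which $|Q|\ge(c/\ell)^m\gtrsim1$. Near this point $\partial\omega_1$ is a graph over a disc of radius $\gtrsim\tau$. The integral is therefore $\gtrsim\tau^{n-1}\ge\sigma^{1/100}$. With \eqref{eq:transfer} this proves (i). \qed

\subsection{Proof of Proposition \ref{prop:rank} in the other cases}
Here $R=o(\log\lambda)$. The operator $\mathsf X$ is replaced by the following lemma.

\begin{lemma}\label{lem:kernel}
Let $G$ be a sequence of entire functions on $\mathbb C^n$ whose derivatives of order less than $m$ vanish at $0$. Suppose that $|G|\lesssim\lambda$ on every fixed ball, and that $\max|G|\gtrsim1$ on some fixed ball. Then along a subsequence there are great circles $\xi(\theta)$ of the sphere $|\xi|=\rho$ such that the operator on $L^2[0,2\pi]$ with kernel $G(\xi(\theta)-\xi(\theta'))$ has $\sv_{m+1}\gtrsim1$.
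\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:rank} assuming Lemma \ref{lem:kernel}]
\emph{Step 1: a weak limit.} Put $\varphi=\sum\gamma_i\one_{\omega_i}$, where the sum is over the inner points. We claim that on some ball of fixed radius, with centre $y_0\in\omega_1$, the mean of $\varphi$ has modulus at least $1/16$.

In case (b) we may add to $\Gc$ the condition that $\omega_1$ contains a ball of radius $1/(2R_0)$, and the claim follows. Otherwise the window is narrow. Let $w=|f_1|\one_{\omega_1}$ attain its maximum $w_*$ at $y_0$. Since $\omega_1\not\subset S$, the fact $(*)$ gives $w_*\gtrsim\tau^2$. So $\Delta w\ge-2w_*$ weakly, by \eqref{eq:helm}. By the weak Harnack inequality \cite[Theorem 8.18]{GT}, the mean of $w_*-w$ on $B(y_0,\delta)$ is at most $C\delta^2w_*$. Thus $\omega_1$ fills all but a proportion $C\delta^2$ of this ball, and a small $\delta$ proves the claim.

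Move the origin to $y_0$. Along a subsequence $\rho\to\rho_\infty$, and $\varphi$ converges weakly-$*$ to a nonzero $\varphi_\infty\in L^1\cap L^\infty$. The support of $\partial_1\varphi_\infty$ is infinite, since otherwise $\varphi_\infty$ would be constant on almost every line parallel to the first axis. Fix distinct points $y_1,\dots,y_N$ of this support, with $N$ large.

\emph{Step 2: waves that avoid the outer balls.} For a unit vector $\mathbf e$, let $g_{\mathbf e}$ be the average of $e_{\rho\xi}$ over the unit sphere with weight proportional to $e^{\Lambda\xi\cdot\mathbf e}$, where $\Lambda=c_2\log\lambda$. These functions are bounded with all their derivatives, and they converge locally to $e_{\rho_\infty\mathbf e}$. By rotation invariance, the unweighted average of $e^{i\xi\cdot z}$ depends only on $z\cdot z$, and has modulus at most $e^{|\operatorname{Im}\sqrt{z\cdot z}|}$. For $z=\rho u-i\Lambda\mathbf e$ and $\rho|u|>\Lambda$ we have
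\[
|\operatorname{Im}\sqrt{z\cdot z}|\le\frac{\Lambda\rho|u\cdot\mathbf e|}{\sqrt{\rho^2|u|^2-\Lambda^2}} .
\]
The weight has integral $\gtrsim e^\Lambda$. So $|g_{\mathbf e}(u)|\lesssim e^{-c_1\Lambda}$ if $|u\cdot\mathbf e|\le(1-2c_1)|u|$ and $\rho|u|\ge\Lambda/\sqrt{c_1}$. We may assume that the directions of the outer points converge. Choose $c_1$, and then $c_2$, small in terms of $c_0,k,n$. For $\mathbf e$ in a fixed nonempty open set we obtain, after interpolation,
\begin{equation}\label{eq:beam}
\|g_{\mathbf e}\|_{C^2}\le\lambda^{-c}\quad\text{on the outer balls}.
\end{equation}

By \eqref{eq:indep} and analyticity, the functions $\mathbf e\mapsto e^{i\rho_\infty\mathbf e\cdot y_j}$ are linearly independent on that open set. Taking real parts of fixed combinations of the $g_{\mathbf e}$, we get functions $g_1,\dots,g_N$ whose limits satisfy $g_i^\infty(y_j)=\delta_{ij}$. Replace each $e_\xi$ by $h_\xi$ in their definition. This gives $w_1,\dots,w_N\in\Hc$ of norm $\lesssim1$. In $C^2$, $w_j=g_j+O(\sigma)$ on the inner balls and $w_j=O(\sigma)$ on the others.

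\emph{Step 3: the rank.} Let $\Ec$ be the part of $\Ec_3$ that comes from the inner points, and put $G_w(\zeta)=\Ec(we_\zeta)$. Let $m=2r+\operatorname{codim}W$. If $N$ is large, the span of the $w_j$ has a subspace $W_0\subset W$ of dimension $r$ on which all derivatives of $G_w$ of order less than $m$ vanish at $0$.

Take any sequence $w=\sum b_jw_j\in W_0$ with $\sum b_j^2=1$. We may assume that $\sum b_jg_j\to g^\infty$. This limit is nonzero at some $y_j$, so $g^\infty\partial_1\varphi_\infty$ is a nonzero tempered distribution. It does not annihilate some Schwartz function $\chi$ with compactly supported Fourier transform. Hence $\int\varphi\,\partial_1(w\chi)$ has a nonzero limit. By the divergence theorem, \eqref{eq:euler}, and the smallness of $w$ on $S$,
\[
-2\int\varphi\,\partial_1(w\chi)=\Ec(w\chi f_1^2\partial_1f_1)+o(1)=\Ec(w\chi F^2\partial_1F)+o(1).
\]
The Fourier transform of $\chi F^2\partial_1F$ is $\lesssim1$ and is supported in a fixed ball. So $\max|G_w|\gtrsim1$ on that ball. Since $\Ec$ is supported within distance $o(\log\lambda)$ of the origin, $|G_w|\lesssim\tau^{-6}$ on every fixed complex ball. Lemma \ref{lem:kernel} therefore applies to $G_w$.

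Finally, $\Ec_3(wh_\xi h_{-\xi'})=G_w(\xi-\xi')+O(\sigma^{1/2})$ and $\|h_\xi\|\lesssim1$. So the form $(h,h')\mapsto\Ec_3(whh')$ on $\Hc$ has $\sv_{m+1}\gtrsim1$, and its restriction to $W$ has $\sv_{2r}\gtrsim1$. The sequence $w$ was arbitrary and $\|w\|\lesssim1$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:kernel}]
Let $M(t)$ be the maximum of $|G|$ on the complex ball of radius $t$. The three circles theorem, with an arbitrarily large outer radius, gives $M(1)\gtrsim1$ and $M(t)\lesssim M(1)$ for each $t$. Let $M_0$ be the maximum on the real unit ball. The two constants theorem gives $M(1)\le M_0^cM(C)^{1-c}$, so $M(1)\lesssim M_0$. Choose the circle in a plane that contains a point where $M_0$ is attained, and put
\[
H(\theta,\theta')=G(\xi(\theta)-\xi(\theta'))/M_0 .
\]
Call a sequence of periodic entire functions \emph{tame} if it is $\lesssim1$ on every fixed horizontal strip. Write $|\cdot|_\infty$ for the maximum over real points. Then $H$ is tame and $|H|_\infty\ge1$. Call a tame sequence $g$ \emph{small} if $|g|_\infty$ is bounded by a fixed negative power of $\lambda$. By the three lines theorem, such a bound on one horizontal line at bounded height extends, with a different power, to every strip.

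Let $g,h$ be tame functions of one variable. If $|g|_\infty\gtrsim1$, Cartan's minimum modulus estimate \cite[Lecture 11]{Le} gives a line $\operatorname{Im}\theta=y\in[0,1]$ on which $|g|\gtrsim1$. Dividing by $g$ on this line, we obtain two facts.
\begin{enumerate}
\item If $|g|_\infty\gtrsim1$ and $gh$ is small, then $h$ is small.
\item If $gh'-g'h$ is small, then $g(\theta)h(\theta')-g(\theta')h(\theta)$ is small.
\end{enumerate}
Indeed, if (2) failed, then $|g|_\infty\gtrsim1$ along a subsequence on which it fails. Integrating $(h/g)'$ along the line shows that $h-bg$ is small for a constant $|b|\lesssim1$, a contradiction.

Let $U(\theta,\theta')$ be tame, with $|U|_\infty\gtrsim1$ and $U(\theta,\theta)=0$. We claim that
\[
U^*=U\,\partial_\theta\partial_{\theta'}U-\partial_\theta U\,\partial_{\theta'}U
\]
satisfies $|U^*|_\infty\gtrsim1$. Otherwise $U^*$ is small along a subsequence. Apply (2) to $U$ and $\partial_\theta U$ in the variable $\theta'$, and then once more in the variable $\theta$. This shows that the $2\times2$ minors of the kernel $U$ are uniformly small. Let $|U|_\infty$ be attained at $(\theta_0,\theta_0')$. Since $U(\theta,\theta)=0$, the product $U(\theta,\theta_0')U(\theta_0,\theta)$ is small. This contradicts (1).

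Put $U_j=\det(\partial_\theta^i\partial_{\theta'}^{i'}H)_{0\le i,i'<j}$ and $U_0=1$. The Desnanot--Jacobi identity reads $U_j^*=U_{j+1}U_{j-1}$. For $1\le j\le m$ the first row of the matrix vanishes on the diagonal, and hence so does $U_j$. By the claim and induction, $|U_{m+1}|_\infty\gtrsim1$. So at some real point the matrix of derivatives, of size $m+1$, has least singular value $\gtrsim1$. Up to $O(\lambda^{-1/2})$, this matrix is obtained by testing $H$ against derivatives of the Dirichlet kernel of degree $\lceil\log\lambda\rceil$. These have norms $\lesssim1$, and the lemma follows.
\end{proof}

\section{Global results}\label{sec:global}

We prove Theorem \ref{thm:main} in the setting of Section \ref{sec:back}. That setting includes spherical harmonics modulo the antipodal map, so Theorem \ref{thm:sphere} follows as well. Below, $O(T^{-\infty})$ means $O(T^{-A})$ for every $A$. We pass from points to domains by the identity
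\begin{equation}\label{eq:count}
\sum_\omega g(|\omega|)=\int_\M\frac{g(v_x)}{v_x}\,dx .
\end{equation}

\subsection{Joint densities}
Fix $\kappa\in(0,1)$, and call $x_1,\dots,x_k$ \emph{separated} if their mutual distances are at least $T^\kappa$. Let $\gfr$ be the stationary Gaussian field on $\R^n$ with covariance $\lim\Jc_T$. By \eqref{eq:weyl} and \eqref{eq:tail}, around separated points $f$ converges in law to independent copies of $\gfr$. Almost surely $\gfr$ has no singular zeros, so its bounded nodal domains are stable under perturbation. Long domains with volume in $[a,b]$ are controlled by Lemma \ref{lem:round}. Hence on $(0,\infty)^k$ the law of $\mathbf v$ converges vaguely to a product $\nu^{\otimes k}$. By \eqref{eq:BW} and \eqref{eq:count}, $d\nu(t)=c(n,\alpha)\,t\,d\Psi(t)$.

\begin{proof}[Proof of Proposition \ref{prop:density}]
Let $T\to\infty$ in Theorem \ref{thm:local} with $k=1$. For every $\psi\in C_c^\infty(0,\infty)$, the Fourier transform of $\psi\nu$ decays rapidly. So $\Psi$ is smooth.

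Let $t>t_0$. We first find smooth functions $g,h$ near a closed ellipsoid $\overline U$, centred at $0$ and of volume $t$, such that $U$ is a nodal domain of $g$ with regular boundary and $\int_{\partial U}h/|\nabla g|\ne0$. For $\alpha<1$ take a ball, a quadratic $g$, and $h=1$.

For $\alpha=1$, both functions must solve the Helmholtz equation. By continuity there is an ellipsoid of volume $t$ with first Dirichlet eigenvalue $1$, and it is not a ball. Let $g$ be its ground state. By Serrin's theorem \cite{Se}, $|\nabla g|$ is not constant on $\partial U$. So there are analytic boundary values $h$ with $\int_{\partial U}h|\nabla g|=0$ and $\int_{\partial U}h/|\nabla g|\ne0$. By the Fredholm alternative they extend to a solution in $U$. Both $g$ and $h$ continue analytically across $\partial U$.

In either case, $g$ and $h$ can be approximated in $C^1$ near $\overline U$ by elements of the Cameron--Martin space of $\gfr$; see \cite[Section 3.4]{BW} and \cite{CS}. Replace $h$ by such an element. Write $\gfr=\gfr'+\zeta h$, where $\zeta$ is a Gaussian variable independent of $\gfr'$. For a set of $\gfr'$ of positive probability, there is an interval of $\zeta$ on which the volume of the domain at $0$ is a Lipschitz function of $\zeta$ and takes values on both sides of $t$. By Fatou's lemma, $\liminf_{\delta\to0}\nu([t,t+\delta])/\delta>0$.
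\end{proof}

Let $\mathbf I=I_1\times\dots\times I_k$, where the intervals $I_i$ lie in a fixed compact subset of $(a,b)$ and have length at least $T^{-2n}$. Let $\psi\ge0$ equal $1$ near all such boxes. Convolve the law of $\mathbf v$ on $E$, weighted by $\psi$, with a nonnegative Schwartz kernel of integral one, dilated so that its Fourier transform is supported in $[-T^{4n},T^{4n}]^k$. Apart from a mass $O(T^{-\infty})$, this moves points by less than $T^{-3n}$. We compute the density of the convolution by Fourier inversion. For $\lambda\le(2/s)^C$ we bound the Fourier transform by $C\,\Pb(E)$, and for larger $\lambda$ we use Theorem \ref{thm:local}. For separated points, $s\ge1/T$ and $E\in\Fc_s$, we obtain
\begin{equation}\label{eq:wegner}
\Pb(E,\ \mathbf v\in\mathbf I)\le C\big(s^{-C}\Pb(E)+s\big)|\mathbf I| .
\end{equation}
If $E$ is the sure event, the density converges uniformly, by dominated convergence. So, uniformly for separated points,
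\begin{equation}\label{eq:llt}
\Pb(\mathbf v\in\mathbf I)=\nu^{\otimes k}(\mathbf I)+o(|\mathbf I|).
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}, parts (1) and (2)}
We discard a small proportion of the domains, and compute the factorial moments of the rest. Take $\kappa=1/2$ and a large constant $R$. Put $s_j=2^{-j}R^{-2}$ for $0\le j\le j_T$, where $s_{j_T}\asymp\log^{-2}T$. Let $E_x$ be the event that $f^{s_0}$ is $R$-regular at $x$ and
\[
\|f^{s_j}-f^{s_{j-1}}\|_{C^2(B(x,R))}\le s_j^{1/2},\qquad1\le j\le j_T .
\]
The condition with index $j\ge0$ belongs to $\Fc_{s_j}$. By Lemma \ref{lem:round} and \eqref{eq:tail}, it fails with probability $O(s_j^{A})$ for every $A$. Summing \eqref{eq:wegner} over $j$ gives, for separated points,
\begin{equation}\label{eq:discard}
\Pb(E_{x_i}^c,\ \mathbf v\in\mathbf I)\le CR^{-2}|\mathbf I| .
\end{equation}
On $E_x$, apart from probability $O(e^{-c\log^4T})$, the function $f$ is within $\tau_R/4$ of $f^{s_0}$ in $C^2(B(x,R))$. By Lemma \ref{lem:round}, case (b) of Theorem \ref{thm:local} applies to $E=\bigcap E_{x_i}$, with $s=s_{j_T}$. The proof of \eqref{eq:wegner} then gives, for \emph{arbitrary} points,
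\begin{equation}\label{eq:minami}
\Pb\Big(\Dc\cap\bigcap_iE_{x_i},\ \mathbf v\in\mathbf I\Big)\le(\log T)^C|\mathbf I| .
\end{equation}

Choose an independent uniform point $x$ in each nodal domain, and retain the domain if $E_x$ occurs. Let $I_i\subset J$. The expected number of $k$-tuples of distinct retained domains with volumes in $\mathbf I$ is
\[
\int_{\M^k}\E\Big[\one_\Dc\prod_i\frac{\one_{E_{x_i}}\one_{I_i}(v_{x_i})}{v_{x_i}}\Big]dx_1\cdots dx_k .
\]
The tuples of points that are not separated form a proportion $O(T^{-n/2})$. By \eqref{eq:minami} they contribute $o(V^k|\mathbf I|)$. For separated points, Lemma \ref{lem:round} lets us drop $\one_\Dc$. Applying \eqref{eq:llt} to small sub-boxes, and using \eqref{eq:discard} and the positivity of $\Psi'$, we find that the integral equals
\begin{equation}\label{eq:factorial}
\big(1+O(R^{-2})+o(1)\big)\prod_iN_T\Psi(I_i).
\end{equation}
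By \eqref{eq:discard}, the expected number of discarded domains with volume in $I_1$ is $O(R^{-2}N_T\Psi(I_1))$.

Now let $R\to\infty$ slowly. The cases $k=1,2$ of \eqref{eq:factorial} give part (1). For part (2), take $J$ to be a neighbourhood of $t$. By \eqref{eq:factorial}, all the factorial moment measures of the rescaled retained points converge to those of the Poisson process, and this implies convergence in distribution. The expected number of discarded points in a bounded interval tends to zero. \qed

\subsection{Proof of Theorem \ref{thm:main}, part (3)}
Take $\psi\in C_c^\infty(a,b)$ with $\psi\ge0$ and $\psi(t)=1/t$ near $J$. Let $\mu=V^{-1}\int\psi(v_x)\delta_{v_x}dx$. Convolve $\mu$ with a kernel as above, of bandwidth $T^{n-\epsilon/2}$. Split the resulting density into Littlewood--Paley pieces $X_\Lambda$, where $\Lambda$ is dyadic and $X_\Lambda$ has frequencies of modulus in $[\Lambda/2,2\Lambda]$. Thus
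\[
X_\Lambda(t)=\frac1V\int\psi(v_x)\vartheta_\Lambda(t-v_x)\,dx,\qquad|\vartheta_\Lambda(t)|\le C_A\Lambda(1+\Lambda|t|)^{-A}.
\]
Write $\E X_\Lambda(t)^{2m}$ as an average over $2m$ points. Join two of them if their distance is less than $T^\kappa$, where $\kappa=\epsilon/4n$.

If some point is isolated, Fourier inversion and Theorem \ref{thm:local}(a) bound the integrand by $C\Lambda^{-2}$. Otherwise the graph has $j\le m$ components. Such tuples form a proportion $O((T^{n\kappa}/V)^{2m-j})$. By \eqref{eq:wegner}, applied to one point from each component, the integrand is $O(\Lambda^{2m-j})$. So these tuples contribute $O(T^{-\epsilon m/4})$.

For large $m$ we conclude that $\E X_\Lambda(t)^{2m}\le C\Lambda^{-2}$. Also, $X_\Lambda$ decays rapidly away from the support of $\psi$. By Nikolskii's inequality,
\[
\E\|X_\Lambda\|_\infty^{2m}\le C\Lambda\int\E X_\Lambda(t)^{2m}dt\le C/\Lambda .
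\]
Hence $\sum_{\Lambda\ge\Lambda_0}\E\|X_\Lambda\|_\infty\to0$ as $\Lambda_0\to\infty$, uniformly in $T$. The part with bounded frequencies converges by \eqref{eq:BW}. So the smoothed density converges to $c(n,\alpha)\Psi'$ uniformly near $J$, in probability. Apart from a mass $O(T^{-\infty})$, the smoothing moves points by $o(\delta_T)$. Since $\nod(f)/N_T\to1$, this proves \eqref{eq:uniform}. \qed

\subsection{Proof of Theorem \ref{thm:main}, part (4)}\label{sec:log}
We resample a tiny part of $f$, and show that the volumes near a given value move almost independently. Case (c) of Theorem \ref{thm:local} now applies, so for arbitrary points
\begin{equation}\label{eq:all}
\Pb(\Dc,\ \mathbf v\in\mathbf I)\le C|\mathbf I| .
\end{equation}
Put $\kappa_0=10^{-3}$, $\epsilon_0=10^{-4}$ and $\sigma=T^{-n+3\epsilon_0}$. Write $f=f^\sigma+\sigma Y$. The nodal set of $f^\sigma$ has the same law as that of $f$. Cover a neighbourhood of $J$ by half-overlapping intervals $I^*$ of length $T^{-n+\epsilon_0}$. Let $I^{**}$ be the concentric interval of length $T^{-n+1/10}$. We ignore events of probability $O(T^{-\infty})$. By Lemma \ref{lem:landis} and \eqref{eq:tail}, we may then assume that domains with volume in $[a,b]$ have diameter at most $\log T$, and that $f^\sigma$ and $Y$ have $C^3$ norm at most $\log T$.

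\emph{Step 1: few correlated domains.} Call two domains \emph{linked} if the $C^2$ norm of $K$ exceeds $T^{-1/4}$ on the product of their $2\log T$-neighbourhoods. The mean of $K^2$ over $\M\times\M$ is $1/\dim\Hc=O(1/T)$. By elliptic regularity, the same bound holds for the squared $C^2$ norm on products of unit balls. So pairs of points from linked domains lie in a deterministic set of proportion $O(T^{-1/3})$.

By \eqref{eq:all}, the expected number of families of $m$ disjoint linked pairs with volumes in $I^{**}$ is $O(T^{m/5-m/3})$. Fix a large $m$. With probability tending to one, the following holds for every $I^{**}$, for both $f$ and $f^\sigma$. After $2m$ domains are deleted, the domains with volume in $I^{**}$ are pairwise unlinked.

\emph{Step 2: few unstable domains.} Call a domain of $f$ \emph{unstable} if $\min_{\partial\omega}|\nabla f|\le2T^{-\kappa_0}$. Suppose that $\|K\|_{C^2}\le T^{-1/4}$ on $B(x_i,\log T)\times B(x_j,\log T)$ for all $i\ne j\le m$, as is the case for points from unlinked domains. Then the $1$-jets of $f$ at one point from each ball are jointly nondegenerate. The net argument of Lemma \ref{lem:cover} shows that with probability $1-O(T^{-\kappa_0m/2})$, some ball has no point where $|f|+|\nabla f|\le3T^{-\kappa_0}$.

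Repeat the proof of \eqref{eq:wegner} with the factor of Remark \ref{rem:extra}(2), where $\one_{[0,2]}\le\theta\le\one_{[-1,3]}$. Use the last estimate for $\lambda\le T^{\epsilon_0}$. The expected number of $m$-tuples of unlinked unstable domains with volumes in $I^*$ is then $O(T^{2\epsilon_0m-\kappa_0m/2})$. Take $m$ large and use Step 1. With probability tending to one, each $I^*$ contains $O(1)$ volumes of unstable domains.

\emph{Step 3: linearization.} The \emph{candidates} for $I^*$ are the domains $\omega$ of $f^\sigma$ that have volume in $I^{**}$, satisfy $\min_{\partial\omega}|\nabla f^\sigma|\ge T^{-\kappa_0}$, and were not deleted in Step 1. By part (3), we may assume that there are at most $T^{1/9}$ of them. Each candidate deforms into a domain of $f$. By \eqref{eq:variation} and Remark \ref{rem:extra}(1), the new volume is
\[
z_\omega+O(T^{-n-1}),\qquad z_\omega=|\omega|+\sigma\langle g_\omega,Y\rangle,\qquad T^{-\epsilon_0}\le\|g_\omega\|\le T^{3\kappa_0}.
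\]
By Step 2, these account for all but $O(1)$ of the nodal volumes of $f$ in $I^*$.

Condition on $f^\sigma$. For distinct candidates, $|\langle g_\omega,g_{\omega'}\rangle|\le T^{6\kappa_0-1/4}$. So the correlation matrix of the Gaussian vector $(z_\omega)$ is within $o(1)$ of the identity in Hilbert--Schmidt norm. Let $\mathbb Q$ be the product of its marginal laws. The density of the true law with respect to $\mathbb Q$ tends to $1$ in $L^2(\mathbb Q)$. In particular, an event $E$ has probability at most $2\mathbb Q(E)^{1/2}$.

Under $\mathbb Q$, the number of $z_\omega$ in an interval $I\subset I^*$ is a sum of independent Bernoulli variables. Its mean is $\int_Ip$, where $p$ is a sum of Gaussian densities of widths at least $T^{\epsilon_0}|I^*|$. Hence $p$ is constant on $I^*$, up to a factor $1+o(1)$ and an error $O(T^{-\infty})$. Chernoff's inequality for $I^*$ itself, compared with part (3), identifies the constant. With probability tending to one, $p=(1+o(1))N_T\Psi'$ on every $I^*$.

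If $T^n\delta_T/\log T\to\infty$, Chernoff's inequality shows that a fixed relative deviation in an interval $I\subset I^*$ of length at least $\delta_T/2$ has probability $O(T^{-\infty})$. Take a union bound over all $I^*$ and all $I$ with endpoints in $T^{-n}\mathbb Z$. Longer intervals are covered by part (3). This proves \eqref{eq:uniform}.

For the last assertion, divide one $I^*\subset J$ into intervals of length $c\,T^{-n}\log T$. For small $c$, each of them contains no $z_\omega$ with $\mathbb Q$-probability at least $T^{-\epsilon_0/2}$. These events are pairwise negatively correlated, and there are at least $T^{\epsilon_0}/\log T$ of them. By Chebyshev's inequality, one of them occurs with probability tending to one. The middle half of that interval contains $O(1)$ nodal volumes of $f$, so a subinterval of comparable length contains none. \qed

\section{Final remark}
We expect part (4) of Theorem \ref{thm:main} to hold for all windows, but we have not proved this. For wide windows we obtain \eqref{eq:all} for nearby points only in the truncated form \eqref{eq:minami}. This is enough for a single interval. It does not exclude that, somewhere in $J$, many thin neighbouring domains have almost the same volume.

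\begin{thebibliography}{99}
\bibitem{AP} J. Angst and G. Poly, On the absolute continuity of random nodal volumes, \emph{Ann. Probab.} 48 (2020).
\bibitem{BMM} D. Beliaev, M. McAuley and S. Muirhead, Smoothness and monotonicity of the excursion set density of planar Gaussian fields, arXiv:1905.09759.
\bibitem{BMW} D. Beliaev, S. Muirhead and I. Wigman, Mean conservation of nodal volume and connectivity measures for Gaussian ensembles, arXiv:1901.09000.
\bibitem{BW} D. Beliaev and I. Wigman, Volume distribution of nodal domains of random band-limited functions, \emph{Probab. Theory Related Fields} 172 (2018), 453--492. Numbering as in arXiv:1606.05766.
\bibitem{CH} Y. Canzani and B. Hanin, Scaling limit for the kernel of the spectral projector and remainder estimates in the pointwise Weyl law, \emph{Anal. PDE} 8 (2015).
\bibitem{CS} Y. Canzani and P. Sarnak, Topology and nesting of the zero set components of monochromatic random waves, \emph{Comm. Pure Appl. Math.} 72 (2019).
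\bibitem{CTV} K. Costello, T. Tao and V. Vu, Random symmetric matrices are almost surely nonsingular, \emph{Duke Math. J.} 135 (2006).
\bibitem{Da} H. Davenport, Cubic forms in sixteen variables, \emph{Proc. Roy. Soc. London Ser. A} 272 (1963).
\bibitem{ESY} L. Erd\H os, B. Schlein and H.-T. Yau, Local semicircle law and complete delocalization for Wigner random matrices, \emph{Comm. Math. Phys.} 287 (2009).
\bibitem{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.
\bibitem{Ho} L. H\"ormander, The spectral function of an elliptic operator, \emph{Acta Math.} 121 (1968).
\bibitem{Le} B. Ya. Levin, \emph{Lectures on Entire Functions}, Amer. Math. Soc., 1996.
\bibitem{Lu} D. Luecking, Finite rank Toeplitz operators on the Bergman space, \emph{Proc. Amer. Math. Soc.} 136 (2008).
\bibitem{Mi} N. Minami, Local fluctuation of the spectrum of a multidimensional Anderson tight binding model, \emph{Comm. Math. Phys.} 177 (1996).
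\bibitem{NS1} F. Nazarov and M. Sodin, On the number of nodal domains of random spherical harmonics, \emph{Amer. J. Math.} 131 (2009).
\bibitem{NS2} F. Nazarov and M. Sodin, Asymptotic laws for the spatial distribution and the number of connected components of zero sets of Gaussian random functions, arXiv:1507.02017.
\bibitem{PS} G. Peccati and M. Stecconi, Nodal volumes as differentiable functionals of Gaussian fields, arXiv:2403.20243.
\bibitem{Pr} L. Priya, Concentration for nodal component count of Gaussian Laplace eigenfunctions, arXiv:2012.10302.
\bibitem{SW} P. Sarnak and I. Wigman, Topologies of nodal sets of random band-limited functions, \emph{Comm. Pure Appl. Math.} 72 (2019), 275--342.
\bibitem{Se} J. Serrin, A symmetry problem in potential theory, \emph{Arch. Rational Mech. Anal.} 43 (1971).
\bibitem{So} C. Sogge, \emph{Hangzhou Lectures on Eigenfunctions of the Laplacian}, Princeton Univ. Press, 2014.
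\bibitem{Sz} G. Szeg\H o, \emph{Orthogonal Polynomials}, 4th ed., Amer. Math. Soc., 1975.
\end{thebibliography}

\end{document}
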